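\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calD}{{\mathcal D}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\mni}{\medskip\noindent}
\newcommand{\Proof}{\mni{\sc Proof:}\ }
\newcommand{\Method}{\mni{\sc Method:}\ }
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\def\DIso{{\sc Design\-Iso}}
\def\CIso{{\sc Chain\-Iso}}
\newcommand{\PROBLEM}[3]{\par\bigskip\noindent\hspace*{1em}%
\parbox{5.2in}{#1\\[.5ex]
\hspace*{1em}\makebox[4em][l]{\sc Given: }\ \parbox[t]{4.2in}{#2}\\[.8ex]
\hspace*{1em}\makebox[4em][l]{\sc Find: }\ \parbox[t]{4.2in}{#3}}\par\bigskip}

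\title{Projective Plane Isomorphism with Short Chains of Subplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1978, Miller showed that isomorphism of projective planes of order $n$ can be
tested in $n^{O(\log\log n)}$ time. Babai and Luks later obtained the same bound
for symmetric designs with bounded $\lambda$. The exponent is the length of a
chain of subplanes in which the order is squared at each step. We show that every
plane has a much shorter chain: it is generated by
$O(\log\log n/\log\log\log n)$ points. Since isomorphisms can be lifted along a
fixed chain in polynomial time, this gives a deterministic isomorphism test in
$n^{O(\log\log n/\log\log\log n)}$ time. Both results hold for symmetric designs
with any fixed $\lambda$.
\end{abstract}

\section{Introduction}
\label{intro}

The standing bound for testing isomorphism of projective planes of order $n$ is
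$n^{O(\log\log n)}$, due to Miller \cite{Mil78}. By Bruck's inequality
\cite{Br55}, a proper subplane has order at most $\sqrt n$. So $\log\log n+O(1)$
points generate the plane, and one tries all of their possible images. Babai and
Luks \cite{BL83} used permutation groups to carry this bound over to symmetric
designs with bounded $\lambda$.

Neighboring problems have since seen a great deal of progress. Quasipolynomial
algorithms were found for Steiner designs \cite{BW13}, \cite{CST13} and then for
all graphs \cite{Ba16}. Recent preprints give time $2^{o(\log^2 n)}$ for graphs
\cite{CL26}, $n^{O(\log\log n)}$ for strongly regular graphs \cite{SRG26}, and
polynomial time for groups \cite{GpI26}. None of these bounds improves Miller's
for planes. To our knowledge it has remained open whether planes can be tested in
time $n^{o(\log\log n)}$, and whether they can be generated by $o(\log\log n)$
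points. We answer both questions affirmatively.

Our lifting step is taken from Luks's treatment of group isomorphism \cite{Luk15}, which
builds on work of Rosenbaum and Wagner \cite{RW15}. There one fixes a chain of
subobjects in each input. Isomorphisms that match the chains are lifted one level
at a time, by passing to an easily described supergroup and cutting it down with a
set-stabilizer. That takes polynomial time, so the only real expense is the number
of chains to be tried. We apply this lifting to the following problem, in which
$\lambda$ is fixed. Projective planes are the case $\lambda=1$.

\PROBLEM{\DIso}
{Symmetric $(v,k,\lambda)$ designs $\calD,\calD'$, by incidence matrices.}
{The coset of isomorphisms from $\calD$ to $\calD'$ (possibly empty).}

\begin{theorem}
\label{main}
{\sl For each fixed $\lambda$, \DIso\ can be solved deterministically in time
$$v^{O(\log\log v/\log\log\log v)}.$$
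In particular, isomorphism of projective planes of order $n$ can be tested in time
$n^{O(\log\log n/\log\log\log n)}$.}
\end{theorem}

A sequence of points determines a chain of configurations, obtained by repeatedly
adjoining the blocks through two known points and the points on two known blocks.
The sequence {\it generates\/} the design if the chain reaches everything. The
fixed-chain subproblem is then

\PROBLEM{\CIso}
{Symmetric $(v,k,\lambda)$ designs $\calD,\calD'$;\\
points $x_1,\ldots,x_g$ that generate $\calD$;\\
points $x'_1,\ldots,x'_g$ of $\calD'$.}
{The coset of isomorphisms that map $x_j$ to $x'_j$ for all $j$.}

\begin{theorem}
\label{chain}
{\sl For each fixed $\lambda$, \CIso\ is in polynomial time.}
\end{theorem}

\noindent
We claim no novelty for Theorem~\ref{chain}. It is immediate for planes, and its
substance underlies the bound in \cite{BL83}. We include the short proof that the
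method of \cite{Luk15} provides. The new ingredient is the reduction in the number
of chains.

\begin{theorem}
\label{generation}
{\sl For each fixed $\lambda$, every symmetric $(v,k,\lambda)$ design is generated
by at most $(9+o(1))\log\log v/\log\log\log v$ points.}
\end{theorem}

To see the idea, consider a subfield with $m$ elements in a much larger finite
field. Distinct polynomials of degree less than $K$ seldom agree, so adjoining a
typical element produces at least $m^K$ elements. This argument uses the field
axioms, and the coordinate ring of an arbitrary plane need not be associative or
distributive. We construct a substitute for polynomials from joins, meets and
$O(K^8)$ random constants, using only the eigenvalues of the incidence matrix. One
choice of constants works for all coefficient sequences at once, including
sequences that are themselves built from the constants. Thus we pay for the
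constants once, and thereafter each new point raises the size of the subplane to a
power $\Omega(K)$.

We do not obtain polynomial time, and we do not know whether a bounded number of
points always generates a plane. We also note that only finitely many symmetric
designs are known for each $\lambda>1$, so planes are the case of main interest.

\medskip
Theorem~\ref{chain} is proved in \S\ref{key}. In \S\ref{nice} we construct random
geometric functions whose values at many arguments are nearly independent. These
are used in \S\ref{short} to prove Theorem~\ref{generation}. The pieces are
assembled in \S\ref{iso}.

\bigskip\noindent
{\bf Notation.}

\medskip
A {\it symmetric $(v,k,\lambda)$ design}, with $k>\lambda\ge1$, has a set $\calP$ of
$v$ points and a set $\calB$ of $v$ blocks. Each block has $k$ points and each
point is on $k$ blocks. Two distinct points are on exactly $\lambda$ common blocks,
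and two distinct blocks have exactly $\lambda$ common points. We identify a block
with its set of points. From $\lambda(v-1)=k(k-1)$ we get
\begin{equation}
\label{vk}
k^2/(2\lambda)\le v\le k^2 .
\end{equation}

An {\it element\/} is a point or a block. A set of elements is {\it closed\/} if it
contains all blocks through any two of its points and all points common to any two
of its blocks. The smallest closed set containing $X$ is $\gen X$, and $X$
{\it generates\/} the design if $\gen X=\calP\cup\calB$.

For distinct points $x,x'$ we fix, once and arbitrarily, a block $x\vee x'$ through
both. For distinct blocks $\ell,\ell'$ we fix a common point $\ell\wedge\ell'$.
These operations are undefined on equal or undefined arguments. Closed sets are
closed under both. The choices are used only in existence proofs.

Logarithms are to the base 2. Permutation groups are specified by generators, and
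cosets by a group and a representative. For the standard polynomial-time operations
on them, see \cite{Se03}.

\section{The fixed-chain subproblem}
\label{key}

We need one tool from \cite{Luk82}; see also \cite[\S3.1]{Luk15}. For a fixed $d$,
let $\Gamma_d$ be the class of finite groups whose composition factors have order
at most $d$. It is closed under subgroups, quotients and extensions.

\begin{lemma}[Luks]
\label{setstab}
{\sl Fix $d$. Given $G\le\Sym(\Omega)$ with $G\in\Gamma_d$, and
$\Delta,\Delta'\subseteq\Omega$, the coset
$\{\gamma\in G\mid \Delta^\gamma=\Delta'\}$ can be found in polynomial time.}
\end{lemma}

\subsection{Theory}

Given an instance of \CIso, put $\Omega_0=\{x_1,\ldots,x_g\}$. Let $\Delta_i$ be the
set of ordered pairs of distinct elements of $\Omega_i$ of the same kind (two
points or two blocks). For $(\alpha,\beta)\in\Delta_i$, let $N(\alpha,\beta)$ be
the set of $\lambda$ elements incident with both. Put
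$$\Omega_{i+1}=\Omega_i\cup\bigcup_{(\alpha,\beta)\in\Delta_i}N(\alpha,\beta).$$
Then $\Omega_m=\calP\cup\calB$ for some $m\le2v$. Primes denote the corresponding
objects for $\calD'$.

Let $\calI_i$ be the set of bijections $\Omega_i\to\Omega'_i$ that preserve kind,
incidence and non-incidence, map each $x_j$ to $x'_j$, and map $\Omega_j$ onto
$\Omega'_j$ for all $j\le i$. It is empty or a coset of the group $G_i$ obtained by
comparing the first input with itself. The answer to \CIso\ is $\calI_m$.

To lift from $\calI_i$ to $\calI_{i+1}$, we list each new element once for every
pair that produces it:
$$\widehat\Omega_i=\Omega_i\ \dot\cup\
\{(\alpha,\beta,\gamma)\mid(\alpha,\beta)\in\Delta_i,\ \gamma\in N(\alpha,\beta)\}.$$
Let $\pi:\widehat\Omega_i\to\Omega_{i+1}$ be the surjection that fixes $\Omega_i$
and sends $(\alpha,\beta,\gamma)$ to $\gamma$. Let $\calL_i$ be the set of
bijections $\widehat\Omega_i\to\widehat\Omega'_i$ that restrict to some
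$\phi\in\calI_i$ and map the triples over each $(\alpha,\beta)$ to the triples over
$(\alpha^\phi,\beta^\phi)$. Finally, consider the two binary relations on
$\widehat\Omega_i$ given by
\begin{equation}
\label{rels}
\pi(\xi)=\pi(\eta),\qquad\qquad \pi(\xi)\mbox{ is incident with }\pi(\eta).
\end{equation}

\begin{lemma}
\label{lift}
{\sl Suppose $\calI_i\ne\emptyset$.
\begin{enumerate}[\rm (i)]
\item $\calL_i$ is a coset of a group that maps onto $G_i$ with kernel
$(S_\lambda)^{|\Delta_i|}$. Given $\calI_i$, it can be constructed in polynomial
time.
\item The members of $\calL_i$ that carry each relation in {\rm(\ref{rels})} onto
its primed counterpart induce, through $\pi$, exactly the members of $\calI_{i+1}$.
\end{enumerate}}
\end{lemma}

\Proof There are exactly $\lambda$ triples over each pair. So any $\phi\in\calI_i$,
and any generator of $G_i$, can be lifted by matching triples arbitrarily, pair by
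pair. The lifts of the identity permute the triples over each pair independently.
This proves (i).

A member of $\calL_i$ that respects the first relation induces a bijection
$\Omega_{i+1}\to\Omega'_{i+1}$ extending some $\phi\in\calI_i$. This bijection
preserves kind, and the second relation says that it preserves incidence and
non-incidence. Conversely, any $\psi\in\calI_{i+1}$ restricts to a member of
$\calI_i$ and maps $N(\alpha,\beta)$ onto $N(\alpha^\psi,\beta^\psi)$. Acting
coordinatewise on triples, it gives a member of $\calL_i$ that respects both
relations. \QED

\subsection{Algorithm}

The set $\calI_0$ has at most one member and is found by inspection. For
$i=0,\ldots,m-1$, perform the following steps, stopping if a coset is empty.

\mni{\bf Step 1.} Construct $\calL_i$ from $\calI_i$.

\Method Lemma~\ref{lift}(i). \QED

\noindent{\bf Step 2.} Cut $\calL_i$ down and project it to obtain $\calI_{i+1}$.

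\Method Let $d=\lambda!$. The group $G_0$ is trivial. By Lemma~\ref{lift}, applied to
two copies of the first input, and induction, both $G_i$ and the group underlying
$\calL_i$ lie in $\Gamma_d$. Pull the primed relations back to $\widehat\Omega_i$
along a representative of $\calL_i$. The conditions of Lemma~\ref{lift}(ii) are
then imposed by Lemma~\ref{setstab}, in the action on two copies of
$\widehat\Omega_i\times\widehat\Omega_i$. Since
$|\widehat\Omega_i|\le2v+2\lambda v^2$, this takes polynomial time. \QED

This proves Theorem~\ref{chain}.

\section{Spread functions}
\label{nice}

In \S\S\ref{nice}--\ref{short}, we work in one design and assume that $k$ exceeds a
threshold depending only on $\lambda$.

\subsection{Densities and mixing}

Finite sets carry the uniform probability measure, and $\|\cdot\|$ is the
corresponding $L^2$ norm. For a real function $\varphi$ on $\Omega^S$ and
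$T\subseteq S$, let $\varphi_T$ be the function on $\Omega^T$ obtained by averaging
over the other coordinates. Note that $\|\varphi_T\|\le\|\varphi\|$.

The first lemma is the tensor power of the usual eigenvalue bound for designs
(cf.\ \cite{Ha95}). For $z\in\calP^S$ and $\ell\in\calB^S$, we write $z\in\ell$ if
there is incidence in every coordinate.

\begin{lemma}
\label{mixing}
{\sl For real functions $\sigma$ on $\calP^S$ and $w$ on $\calB^S$,
$$(vk)^{-|S|}\sum_{z\in\ell}\sigma(z)w(\ell)\ \le\
\sum_{T\subseteq S}k^{-|T|/2}\,\|\sigma_T\|\,\|w_T\|,$$
where the first sum is over all incident pairs $(z,\ell)$.}
\end{lemma}

\Proof Let $N:L^2(\calB)\to L^2(\calP)$ average over the blocks through a point, let
$J$ average over all blocks, and put $N_0=N-J$. The incidence matrix times its
transpose is $k-\lambda$ times the identity plus $\lambda$ times the all-ones
matrix. Hence $N_0$ has operator norm $\sqrt{k-\lambda}/k\le k^{-1/2}$. The left
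side is the inner product of $\sigma$ with $(J+N_0)^{\otimes S}w$. On expanding,
this is the sum over $T$ of the inner products of $\sigma_T$ with
$N_0^{\otimes T}w_T$. \QED

Let $f$ be a random partial function from $\calP$ to a set $\Omega\subseteq\calP$.
The set $\Omega$ will be a block or all of $\calP$. For $S\subseteq\calP$, the
{\it density\/} of $f$ on $S$ is the function on $\Omega^S$ given by
$$\mu^S(\omega)=|\Omega|^{|S|}\,\Pr[\,f\mbox{ is defined on $S$ and }f|_S=\omega\,].$$
For $T\subseteq S$ we have $(\mu^S)_T\le\mu^T$ pointwise, and also
$\mu^S(\omega)\le|\Omega|^{|S|-|T|}\mu^T(\omega|_T)$. Together these give
\begin{equation}
\label{extend}
\|\mu^S\|\le|\Omega|^{(|S|-|T|)/2}\,\|\mu^T\| .
\end{equation}

\mni{\bf Definition.}
\begin{enumerate}[(a)]
\item $f$ is {\it $(t,c)$-spread\/} if $\|\mu^S\|\le c^{|S|}$ whenever $|S|\le t$.
\item $f$ has {\it cost\/} at most $L$ if, for every outcome of $f$, there is a set $X$
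of at most $L$ elements such that $f(y)\in\gen{X\cup\{y\}}$ for all $y$ at which
$f$ is defined.
\item The {\it defect\/} of $f$ is the probability that $f(y)$ is undefined, where
$y\in\calP$ is uniform and independent of $f$.
\end{enumerate}

Suppose $f$ is $(t,c)$-spread, $|S|\le t$, and $Z_y\subseteq\Omega$ satisfies
$|Z_y|\le\varepsilon|\Omega|$ for each $y\in S$. By Cauchy--Schwarz,
\begin{equation}
\label{hit}
\Pr[\,f(y)\in Z_y\mbox{ for all }y\in S\,]\le(c\sqrt\varepsilon)^{|S|}.
\end{equation}

The goal of this section is

\begin{proposition}
\label{spread}
{\sl There is a constant $c_2$, depending only on $\lambda$, with the following
property. For every integer $t\ge3$ there is a random partial function
$h:\calP\to\calP$ that is $(t,c_2)$-spread, has cost at most $10t^7$, and has defect
at most $c_2t^7k^{-1/2}$.}
\end{proposition}

We start with projection from a random center. Put $c_0=2\lambda^2$.

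\begin{lemma}
\label{base}
{\sl For any block $B$, there is a $(2,c_0)$-spread random partial function
$\calP\to B$ of cost at most $2$ and defect at most $4\lambda/k$.}
\end{lemma}

\Proof Choose $z\in\calP$ uniformly, and put $f(y)=(y\vee z)\wedge B$ for
$y\notin B\cup\{z\}$. The cost is at most $2$, and the defect is at most
$(k+1)/v\le4\lambda/k$. The density on a set that meets $B$ is zero, so let
$y,y'\notin B$ be distinct.

If $f(y)=u$, then $z$ is on one of the $\lambda$ blocks through $y$ and $u$. So
$\mu^{\{y\}}\le k\cdot\lambda k/v\le2\lambda^2$, by (\ref{vk}).

For the pair $\{y,y'\}$, split the density in two. Among the $z$ with
$y\vee z\ne y'\vee z$, at most $\lambda^3$ give prescribed values $(u,u')$: there
are $\lambda$ choices for each of the two blocks, and then $\lambda$ for $z$. This
part of the density is at most $k^2\lambda^3/v\le2\lambda^4$ pointwise. The
remaining $z$ lie on blocks through both $y$ and $y'$, so they have total probability
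at most $\lambda k/v\le2\lambda^2/k$. A measure of mass $\varepsilon$ on $B^2$ has
density of norm at most $k\varepsilon$. Hence
$\|\mu^{\{y,y'\}}\|\le2\lambda^4+2\lambda^2\le c_0^2$. \QED

\subsection{Amplification}
\label{amplify}

We next define a geometric counterpart of the operation $ab+c$. Barak, Impagliazzo
and Wigderson \cite{BIW06} iterate that operation on independent sources in a prime
field in order to increase their entropy. We borrow the recursion, but apply it to
random functions, in order to increase the parameter $t$.

Fix distinct blocks $B,C$ and distinct points $p,q\notin B\cup C$. For $r,r'\in B$,
put
$$\zeta(r,r')=(p\vee r)\wedge(q\vee r'),$$
leaving this undefined if $p\vee r$ contains $q$ or $q\vee r'$ contains $p$. In all
other cases the two blocks are distinct and $\zeta(r,r')\notin\{p,q\}$. A block
through $p$ or $q$ meets $B$ in $\lambda$ points. It follows that
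\begin{equation}
\label{zetafacts}
\begin{array}{l}
\zeta\mbox{ is undefined on at most }2\lambda^2k\mbox{ pairs, and}\\
\mbox{each point has at most }\lambda^4\mbox{ preimages under }\zeta.
\end{array}
\end{equation}
For $r,r',r''\in B$, put
$$\tau(r,r',r'')=(\zeta(r,r')\vee r'')\wedge C,$$
leaving this undefined if $\zeta(r,r')$ is undefined, if $\zeta(r,r')\in B\cup C$,
or if $r''\in C$. By (\ref{zetafacts}), the number of excluded triples is at most
\begin{equation}
\label{taufacts}
(2\lambda^2k+2\lambda^4k)k+\lambda k^2\le5\lambda^4k^2 .
\end{equation}

In the next two lemmas, $f_1,f_2,f_3$ are independent copies of a random partial
function $f:\calP\to B$ with densities $\mu^S$. We apply $\zeta$ and $\tau$
pointwise. Let $\sigma^S$ be the densities of $\zeta(f_1,f_2):\calP\to\calP$, and
let $\nu^S$ be those of
$$f^+=\tau(f_1,f_2,f_3):\calP\to C.$$

\begin{lemma}
\label{zeta}
{\sl $\|\sigma^S\|\le\lambda^{2|S|}\,\|\mu^S\|^2$.}
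\end{lemma}

\Proof Let $s=|S|$. The squares of the probabilities of the values of
$(f_1|_S,f_2|_S)$ sum to $k^{-2s}\|\mu^S\|^4$. A partial map with at most
$\lambda^{4s}$ preimages per value multiplies such a sum by at most $\lambda^{4s}$.
So $\|\sigma^S\|^2\le v^s\lambda^{4s}k^{-2s}\|\mu^S\|^4$, and $v\le k^2$. \QED

\begin{lemma}
\label{tau}
{\sl $\displaystyle\|\nu^S\|\le(2\lambda^4)^{|S|}
\sum_{T\subseteq S}k^{-|T|/2}\,\|\mu^T\|^3$.}
\end{lemma}

\Proof Let $s=|S|$. For a block $\ell$ and $(r,u)\in B\times C$, write
$\ell\sim(r,u)$ if $\ell\notin\{B,C\}$ and $r,u$ are distinct points of $\ell$. Each
block is related to at most $\lambda^2$ pairs, and each pair to at most $\lambda$
blocks. Extend $\sim$ coordinatewise to tuples, and define $w$ on $\calB^S$ by
$$w(\ell)=\sum_{(r,u)\,:\ \ell\sim(r,u)}\mu^S(r)\,\nu^S(u).$$

Suppose $f^+|_S=u$, and put $z=\zeta(f_1,f_2)|_S$ and $r=f_3|_S$. Then the tuple
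$\ell=z\vee r$ satisfies $z\in\ell$ and $\ell\sim(r,u)$. Since $f_3$ is independent
of $(f_1,f_2)$ and all terms are nonnegative,
$$\|\nu^S\|^2=\sum_u\Pr[f^+|_S=u]\,\nu^S(u)
\le\sum_{z\in\ell}\ \sum_{(r,u)\,:\ \ell\sim(r,u)}
\frac{\sigma^S(z)}{v^s}\,\frac{\mu^S(r)}{k^s}\,\nu^S(u).$$
The right side is $(vk)^{-s}\sum_{z\in\ell}\sigma^S(z)w(\ell)$. So, by
Lemma~\ref{mixing},
\begin{equation}
\label{afterMix}
\|\nu^S\|^2\le\sum_{T\subseteq S}k^{-|T|/2}\,\|(\sigma^S)_T\|\,\|w_T\| .
\end{equation}

Fix $T$ and let $j=|T|$. By Lemma~\ref{zeta},
$\|(\sigma^S)_T\|\le\|\sigma^T\|\le\lambda^{2s}\|\mu^T\|^2$. When $w$ is summed over
a coordinate outside $T$, each pair in that coordinate is counted at most $\lambda$
times. Hence, for $\ell\in\calB^T$,
$$w_T(\ell)\le\Bigl(\frac{\lambda k^2}{v}\Bigr)^{s-j}
\sum_{(r,u)\,:\ \ell\sim(r,u)}\mu^T(r)\,(\nu^S)_T(u).$$
This sum has at most $\lambda^{2j}$ terms, and each $(r,u)\in B^T\times C^T$ occurs
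for at most $\lambda^j$ tuples $\ell$. By Cauchy--Schwarz and (\ref{vk}),
$$\|w_T\|\le\Bigl(\frac{\lambda k^2}{v}\Bigr)^{s-j}
\Bigl(\frac{\lambda^3k^2}{v}\Bigr)^{j/2}\|\mu^T\|\,\|(\nu^S)_T\|
\le(2\lambda^2)^s\,\|\mu^T\|\,\|\nu^S\| .$$
Substitute both bounds in (\ref{afterMix}) and cancel $\|\nu^S\|$. (If it is zero,
there is nothing to prove.) \QED

Put $c_1=16\lambda^8$. The point of the next lemma is that this constant does not
grow under iteration.

\begin{lemma}
\label{step}
{\sl Assume $k\ge c_1^{24}$.
\begin{enumerate}[\rm (i)]
\item If $f$ is $(2,c_0)$-spread, then $f^+$ is $(3,c_1)$-spread.
\item If $f$ is $(t,c_1)$-spread, then $f^+$ is $(\lfloor4t/3\rfloor,c_1)$-spread.
\end{enumerate}}
\end{lemma}

\Proof We bound the terms $k^{-|T|/2}\|\mu^T\|^3$ in Lemma~\ref{tau}.

In (i), a term with $|T|\le2$ is at most $(c_0^3k^{-1/2})^{|T|}\le1$. For $|T|=3$,
(\ref{extend}) gives $\|\mu^T\|\le c_0^2k^{1/2}$, so the term is at most $c_0^6$.
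Thus $\|\nu^S\|\le(4\lambda^4)^{|S|}$ for $|S|\le2$, and
$\|\nu^S\|\le(2\lambda^4)^3\cdot8c_0^6=c_1^3$ for $|S|=3$.

In (ii), let $|T|\le4t/3$, so that $|T|-t\le|T|/4$. Then
$\|\mu^T\|\le c_1^{|T|}k^{|T|/8}$; this is immediate if $|T|\le t$, and otherwise
follows from (\ref{extend}) applied to a $t$-subset of $T$. So every term is at most
$(c_1^3k^{-1/8})^{|T|}\le1$, and $\|\nu^S\|\le(4\lambda^4)^{|S|}\le c_1^{|S|}$. \QED

\mni{\sc Proof of Proposition~\ref{spread}:}
Let $f^{(0)}$ be given by Lemma~\ref{base}. Put $f^{(i+1)}=(f^{(i)})^+$, exchanging
the roles of $B$ and $C$ at each step. By Lemma~\ref{step}, $f^{(i)}$ is
$(t_i,c_1)$-spread, where $t_0=2$, $t_1=3$, and
$t_{i+1}=\lfloor4t_i/3\rfloor\ge\frac65t_i$ for $i\ge1$.

One step uses three copies of the previous function and three constants, namely
$p$, $q$ and the target block. So the costs satisfy $L_{i+1}\le3L_i+3$ and
$L_0\le2$, whence $L_i\le4\cdot3^i$.

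At any single argument, the joint density of three independent copies has norm at
most $c_1^3$. By (\ref{taufacts}) and Cauchy--Schwarz, the probability that their
values are defined but excluded from the domain of $\tau$ is at most
$b=c_1^3\sqrt{5\lambda^4/k}$. So the defects satisfy $e_{i+1}\le3e_i+b$ and
$e_0\le b$, whence $e_i\le2\cdot3^ib$.

Take the least $i$ with $t_i\ge t$. Then $3^i\le t^7$. This is clear if $i=1$;
otherwise $t>t_{i-1}\ge3(6/5)^{i-2}\ge(6/5)^i$, and $(6/5)^7>3$.

Let $h=\zeta(f_1,f_2)$, where $f_1,f_2$ are independent copies of $f^{(i)}$ and
$\zeta$ is formed for their target block. By Lemma~\ref{zeta}, $h$ is
$(t,\lambda^2c_1^2)$-spread. Its cost is at most $2L_i+2\le10t^7$. By
(\ref{zetafacts}), its defect is at most $2e_i+c_1^2\sqrt{2\lambda^2/k}\le5t^7b$.
So $c_2=12\lambda^2c_1^3$ will do. \QED

\section{Short chains}
\label{short}

\subsection{A substitute for polynomials}
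\label{code}

Fix an integer $K$ with $4\le K\le\log k$. A {\it message\/} is a sequence
$a=(a_1,\ldots,a_K)$ of blocks in which consecutive blocks are distinct. Given
points $z_0,\ldots,z_K$, we start at $z_0$ and project successively onto the blocks
of the message, using $z_1,\ldots,z_K$ as centers:
$$x_0=z_0,\qquad x_i=(x_{i-1}\vee z_i)\wedge a_i,\qquad W(a;z_0,\ldots,z_K)=x_K .$$
The next lemma says that this is an almost universal hash function, in the sense of
Carter and Wegman \cite{CW79}, with the $z_i$ as its key.

\begin{lemma}
\label{hash}
{\sl Let $a\ne a'$ be messages. For $0\le i\le K$ there is a set
$Z_i=Z_i(a,a';z_0,\ldots,z_{i-1})$ of at most $6\lambda^3k$ points such that, if
$z_i\notin Z_i$ for all $i$, then $W(a;z_0,\ldots,z_K)$ and $W(a';z_0,\ldots,z_K)$
are defined and distinct.}
\end{lemma}

\Proof Let $x_i,x'_i$ be the two sequences of points. We maintain three assertions:
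\begin{enumerate}[(A)]
\item $x_i$ and $x'_i$ are defined;
\item if $i<K$, then $x_i\notin a_{i+1}$ and $x'_i\notin a'_{i+1}$;
\item if $(a_1,\ldots,a_i)\ne(a'_1,\ldots,a'_i)$, then $x_i\ne x'_i$.
\end{enumerate}
They hold for $i=0$ on taking $Z_0=a_1\cup a'_1$. Let $i\ge1$. If they fail for
$i-1$, put $Z_i=\emptyset$. Otherwise write $x=x_{i-1}$ and $x'=x'_{i-1}$, so that
$x\notin a_i$ and $x'\notin a'_i$. We build $Z_i$ as follows.

First include $x$ and $x'$. For other $z_i$, the blocks $\ell=x\vee z_i$ and
$\ell'=x'\vee z_i$ are defined, with $\ell\ne a_i$ and $\ell'\ne a'_i$. This gives
(A).

If $i<K$, include all points of all blocks that join $x$ to a point of
$a_i\cap a_{i+1}$. There are at most $\lambda^2$ such blocks. Since $\ell$ is then
not one of them, $x_i\notin a_{i+1}$. Do the same for the primed sequence. This
gives (B), with at most $2\lambda^2k$ points.

For (C), suppose first that $a_i\ne a'_i$. Include the at most $\lambda^2k$ points of
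the blocks that join $x$ to a point of $a_i\cap a'_i$. Then $x_i\notin a'_i$, so
$x_i\ne x'_i$.

Suppose next that $a_i=a'_i$ and $x\ne x'$. Include the at most $\lambda k$ points of
the blocks through $x$ and $x'$; this forces $\ell\ne\ell'$. Also, for each
$u\in a_i$, include the common points of any two distinct blocks of which one
contains $x,u$ and the other contains $x',u$. That adds at most $\lambda^3k$
points. If $x_i=x'_i=u$, then $\ell,\ell'$ would be such a pair, with $z_i$ as a
common point. So $x_i\ne x'_i$.

Finally, if $a_i=a'_i$ and $x=x'$, then (C) for $i-1$ shows that the messages agree
through position $i$, and nothing is required.

In all, $|Z_i|\le2+2\lambda^2k+2\lambda^3k\le6\lambda^3k$. \QED

Used directly, Lemma~\ref{hash} consumes $K+1$ new points. We now derive the whole
key from a single point $y$.

\begin{proposition}
\label{codeprop}
{\sl There are a set $U$ of $O(K^8)$ elements and partial functions
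$W_a:\calP\to\calP$, one for each message $a$, such that
\begin{enumerate}[\rm (i)]
\item $W_a(y)\in\gen{U\cup\{a_1,\ldots,a_K,y\}}$ whenever it is defined;
\item for any two distinct messages $a,a'$, the values $W_a(y)$ and $W_{a'}(y)$ are
defined and distinct for all but at most $k^{-1/7}v$ points $y$.
\end{enumerate}}
\end{proposition}

\Proof Put $t=28K+14$ and $\beta=k^{-1/6}$. Let $h_0,\ldots,h_K$ be independent
copies of the random function in Proposition~\ref{spread}, and define
$$W_a(y)=W(a;h_0(y),\ldots,h_K(y)).$$
For every outcome, (i) holds with $|U|\le10(K+1)t^7$. We show that (ii) holds with
positive probability.

Fix $a\ne a'$ and an index $i$. Call $y$ {\it bad\/} for $(a,a',i)$ if
$h_0(y),\ldots,h_i(y)$ are defined and
$$h_i(y)\in Z_i(a,a';h_0(y),\ldots,h_{i-1}(y)).$$
Let $R$ be the number of bad points. Condition on $h_0,\ldots,h_{i-1}$. The sets on
the right are then fixed, and by (\ref{vk}) each contains at most a $12\lambda^4/k$
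fraction of $\calP$. By (\ref{hit}), any $t$ distinct points are all bad with
probability at most $(c_2\sqrt{12\lambda^4/k}\,)^t\le k^{-t/3}$. Thus
$${\mathbb E}\binom Rt\le\binom vt k^{-t/3}.$$
Since $t\le\beta v/2$, the event $R\ge\beta v$ implies
$\binom Rt\ge(\beta/2)^t\binom vt$. By Markov's inequality,
$$\Pr[R\ge\beta v]\le(2k^{-1/6})^t\le k^{-t/7}=k^{-4K-2}.$$
There are at most $(K+1)v^{2K}\le k^{4K+1}$ triples $(a,a',i)$. So, with probability
at least $1-1/k$, every triple has fewer than $\beta v$ bad points.

The expected fraction of points at which some $h_i$ is undefined is at most
$(K+1)c_2t^7k^{-1/2}$. Since $K\le\log k$, this is at most $\beta/2$. So, with
probability at least $1/2$, there are at most $\beta v$ such points.

Fix an outcome for which both events occur. By Lemma~\ref{hash}, each pair
$a\ne a'$ has at most $(K+2)\beta v\le k^{-1/7}v$ exceptional points. \QED

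\subsection{Climbing the chain}
\label{climb}

Messages consist of blocks, whereas the values of $W_a$ are points. To pass from one
to the other we use the nonuniform Fisher inequality \cite{Maj53}.

\begin{lemma}
\label{fisher}
{\sl Let $A$ be a closed set whose points do not all lie on one block of the design.
Then $A$ has at least as many blocks as points.}
\end{lemma}

\Proof For a point $x\in A$, let $r_x$ be the number of blocks of $A$ through $x$.
Two points of $A$ are on exactly $\lambda$ common blocks of $A$, so
$r_x\ge\lambda$. If $r_x=\lambda$, each of those $\lambda$ blocks contains all
points of $A$, contrary to hypothesis. The Gram matrix of the incidence vectors of
the points of $A$ is therefore $\lambda$ times the all-ones matrix plus a positive
diagonal matrix. So these vectors are linearly independent. \QED

Enlarge the set $U$ of Proposition~\ref{codeprop} by three points that lie on no
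common block. Such points exist, since the blocks through two points cover at most
$\lambda k<v$ points. Put $M=\lfloor k^{1/14}\rfloor$.

\begin{proposition}
\label{growth}
{\sl If $A\supseteq U$ is closed and has $m$ points, then there is a point $y$ such
that $\gen{A\cup\{y\}}$ has at least $\min(m^{K/2},M)$ points.}
\end{proposition}

\Proof By Lemma~\ref{fisher}, $A$ has at least $m\ge3$ blocks. So there are at least
$(m-1)^K\ge m^{K/2}$ messages made of blocks of $A$. Select $\min((m-1)^K,M)$ of
them. By Proposition~\ref{codeprop}(ii), at most
$\binom M2k^{-1/7}v\le v/2$ points are exceptional for some selected pair. At any
other point $y$, the selected messages have defined, pairwise distinct values
$W_a(y)$. These lie in $\gen{A\cup\{y\}}$ by Proposition~\ref{codeprop}(i). \QED

For the last few steps, squaring is enough. The following is a form of Bruck's
argument that applies to closed sets.

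\begin{lemma}
\label{square}
{\sl Let $A\ne\calP\cup\calB$ be a closed set with $m$ points.
\begin{enumerate}[\rm (i)]
\item $m\le2k$.
\item If $m>6\lambda$, there are points $z,z'$ such that $\gen{A\cup\{z,z'\}}$ has at
least $m^2/16$ points.
\end{enumerate}}
\end{lemma}

\Proof A closed set containing all points contains all blocks, so there is a point
$z\notin A$. Since $A$ is closed, $z$ is on at most one block of $A$. Call that block
$B_z$, with $B_z=\emptyset$ if there is none. Likewise, a block outside $A$ contains
at most one point of $A$. For each point $x\in A$ off $B_z$, the $\lambda$ blocks
through $x$ and $z$ are outside $A$, so different $x$ give different blocks. Hence
at most $k/\lambda$ points of $A$ are off $B_z$, which proves (i).

For (ii), at most two blocks contain $m/2$ or more points of $A$, since three would
cover at least $3m/2-3\lambda>m$ of them. As $v\ge4k+2$, we can choose distinct
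points $z,z'$ outside $A$ and off these blocks. By the preceding count, each of
$z,z'$ is on at least $\lambda m/2$ blocks of $\gen{A\cup\{z,z'\}}$. Discard the
$\lambda$ blocks through both. This leaves two disjoint families, each with at least
$\lambda(m/2-1)$ blocks. A block of the first family and a block of the second have
$\lambda$ common points, none equal to $z$ or $z'$. A point other than $z,z'$ is on
at most $\lambda$ blocks of each family. So we obtain at least
$\lambda(m/2-1)^2\ge m^2/16$ points. \QED

\mni{\sc Proof of Theorem~\ref{generation}:}
Take $K=\lceil(\log\log k)^{1/9}\rceil$, which lies between $4$ and $\log k$ for
large $k$. Start with $\gen U$, which has at least three points, and apply
Proposition~\ref{growth}
$$j=\left\lceil\frac{\log\log k}{\log(K/2)}\right\rceil
=(9+o(1))\,\frac{\log\log k}{\log\log\log k}$$
times. Since $3^{(K/2)^j}\ge k$, the resulting closed set has at least $M$ points.

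Now apply Lemma~\ref{square}(ii) while the closed set is proper. Each application at
least squares $m/16$. For large $k$ we have $16(M/16)^{16}>2k$, so by
Lemma~\ref{square}(i) we reach the whole design after at most four applications.

Replace each block in $U$ by two of its points. We then have a generating set of at
most $2|U|+j+8$ points. Here $|U|=O((\log\log k)^{8/9})=o(j)$, and
$\log\log k=\log\log v+O(1)$ by (\ref{vk}). \QED

\begin{remark}{\rm
The union bound in Proposition~\ref{codeprop} ranges over all messages in the design.
That is why one set $U$ serves at every level, although the blocks used at later
levels depend on $U$. It is also the limit of the method: a union bound over about
$v^{2K}$ pairs calls for $\Omega(K)$ random constants, and the minimum of
$K+\log\log v/\log K$ has order $\log\log v/\log\log\log v$. We have not tried to
optimize the constant $9$.}
\end{remark}

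\section{Isomorphism of planes and designs}
\label{iso}

We can now prove Theorem~\ref{main}. Designs with $k$ below the threshold of
\S\S\ref{nice}--\ref{short} have bounded size, so they do not affect the time bound.

\mni{\bf Step 1.} Find a shortest sequence of points $x_1,\ldots,x_g$ that generates
$\calD$.

\Method Try all sequences in order of length, computing each closure in polynomial
time. This takes time $v^{g+O(1)}$. \QED

\noindent{\bf Step 2.} For each of the $v^g$ sequences $x'_1,\ldots,x'_g$ of points
of $\calD'$, solve \CIso. Return the union of the answers.

\Method Each call is in polynomial time by Theorem~\ref{chain}, and each isomorphism
is found in exactly one call. The union is therefore empty or a coset of the
automorphism group of $\calD$. In the latter case, fix one isomorphism $\phi$. The
automorphism group is generated by the groups returned by the calls, together with
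the maps $\psi\phi^{-1}$ (apply $\psi$ first), where $\psi$ runs over the returned
representatives. \QED

By Theorem~\ref{generation}, $g=O(\log\log v/\log\log\log v)$, and
Theorem~\ref{main} follows. Randomness entered only in the proof that $g$ is small;
the algorithm itself is deterministic.

\begin{remark}{\rm
For projective planes, the same time suffices for a canonical form. A generating
sequence numbers the elements canonically: order the new elements of each
$\Omega_{i+1}$ by the lexicographically first pair that produces them. Take the
least incidence matrix arising from a shortest generating sequence. Affine planes
are handled in the same way, after passing to the projective completion and marking
the line at infinity.}
\end{remark}

\end{document}
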